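\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue, urlcolor=blue]{hyperref}

\title[Superrigidity of automorphism groups]{Superrigidity of automorphism groups of affine varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem*{question}{Question}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\name}[1]{\textsc{#1\/}}
\DeclareMathOperator{\Ve}{Vec}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\di}{div}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\LND}{LND}
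\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}
\newcommand{\Dp}{\mathrm{D}_p}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}

\begin{document}

\begin{abstract}
We describe how the automorphism group of a complex affine variety $X$ can act on other varieties. Assume only that $X$ has two $\CC^+$-actions which do not commute. We prove that every faithful action of the ind-group $\Aut(X)$ on a variety $Y$ comes with an equivariant rational map from $Y$ to a symmetric power of $X$, and that $\dim Y \ge \dim X$. If $X$ is smooth and flexible with trivial Derksen invariant, for instance a Danielewski surface or an affine homogeneous space of a semisimple group, we treat all actions on normal varieties. In this case the map is a morphism, and the stabilizers have the congruence subgroup property up to a virtually abelian defect. It follows that the only faithful actions in dimension $\dim X$ are those on finite \'etale coverings of $X$, and that every injective endomorphism of the ind-group $\Aut(X)$ is an inner automorphism.
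\end{abstract}

\maketitle

\section{Introduction and Main Results}

All varieties in this paper are irreducible and defined over $\CC$. Let $X$ be an affine variety of dimension $n$. The ind-group $\Aut(X)$ acts on $X$, on its symmetric powers $\Sym^k X$, on its Hilbert schemes of points, and on spaces of tensors and jets. Each of these spaces is made out of finitely many points of $X$ and their infinitesimal neighbourhoods. Our subject is the converse.

\begin{question}
Does every action of the ind-group $\Aut(X)$ on a variety $Y$ arise from finite subsets of $X$ in this way? In particular, does an embedding of ind-groups $\Aut(X) \to \Aut(Y)$ force $\dim X \le \dim Y$?
\end{question}

Earlier work is mostly about isomorphisms. The affine space is determined by its automorphism group (\cite{Kr17}, \cite{CRX23}), and there are similar results for spherical varieties \cite{RvS21}. For the smooth \name{Danielewski} surfaces $\Dp = \{xy = p(z)\}$, $\deg p \ge 2$, \name{Leuenberger} and \name{Regeta} \cite{LR17} showed that the ind-group $\Aut^\circ(\Dp)$ distinguishes $\Dp$ from the other \name{Danielewski} surfaces, although the abstract group together with its algebraic subgroups does not (see also \cite{LRU22}). Their tool is the Lie algebra generated by the locally nilpotent vector fields, which they study by explicit computation. We use the same Lie algebra.

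For diffeomorphism groups the inequality of dimensions was asked for by \name{Ghys} \cite{Gh91} and proved by \name{Hurtado} \cite{Hu15}, and \name{Chen} and \name{Mann} \cite{CM23} described all orbits in terms of jet bundles over configuration spaces. An older result of this kind is that natural bundles have finite order \cite{PT77}. The proofs depend on maps with small support, which do not exist in algebraic geometry.

Let $\U = \U(X) \subset \Aut(X)$ be the subgroup generated by the $\CC^+$-actions, and let $\fu \subset \Ve(X)$ be the linear span of the set $\LND(X)$ of locally nilpotent vector fields. It is a Lie algebra. Throughout, $G$ is a group with $\U \subset G \subset \Aut(X)$.

\begin{definition}
An action of $G$ on a variety $Y$ by automorphisms is \emph{admissible} if

(A1) for every $\delta \in \LND(X)$ the group $\exp(t\delta)$ acts on $Y$ as an algebraic $\CC^+$-action, with velocity field $\rho(\delta)$;

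(A2) the map $\delta \mapsto \rho(\delta)$ extends to a linear map $\rho \colon \fu \to \Ve(Y)$.
\end{definition}

If $G$ is closed, then every action of the ind-group $G$ is admissible (Lemma \ref{admissible}). So our results apply to all homomorphisms of ind-groups $G \to \Aut(Y)$. The first one needs no smoothness, normality or transitivity.

\begin{theorem}\label{thm1}
Let $X$ be an affine variety such that $\U$ is not commutative. Let $G$ act admissibly on a variety $Y$, and assume that $\U$ acts faithfully. Then $\dim Y \ge n$, and for some $k \ge 1$ there is a $G$-equivariant rational map
$$\sigma \colon Y \dashrightarrow \Sym^k X$$
such that the points of the cycles $\sigma(y)$ form a dense subset of $X$. If $\dim Y = n$, then $k = 1$.
\end{theorem}

\begin{remark}
The assumption on $\U$ cannot be dropped. If $\U$ is commutative, then it is a vector group of at most countable dimension. It then acts faithfully and admissibly on $\A^2$ by maps $(x,y) \mapsto (x, y+f(x))$, whatever $n$ is.
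\end{remark}

We obtain a description of all actions, and of all their orbits, under the following condition.
\begin{itemize}
\item[$(*)$] $X$ is smooth, $n \ge 2$, the group $\U$ is transitive on $X$, and the kernels of the non-zero locally nilpotent vector fields generate the algebra $\OO(X)$.
\end{itemize}
In other words, $X$ is smooth and flexible and has trivial \name{Derksen} invariant. Examples are $\A^n$ for $n \ge 2$, the surfaces $\Dp$, and the affine homogeneous spaces of semisimple groups other than a point (Remark \ref{examples}). Under $(*)$ the group $\pi_1(X)$ is finite, and we write $\tilde X$ for the universal covering. For a finite set $S \subset X$ with ideal $\fm_S$ and for $r \ge 1$, define the \emph{congruence subgroup}
$$\U(S,r) := \{ g \in \U \mid g^* f \equiv f \bmod \fm_S^r \text{ for all } f \in \OO(X) \}.$$

\begin{theorem}\label{thm2}
Let $X$ satisfy $(*)$, and let $G$ act admissibly on a normal variety $Y$. Then there are integers $k \ge 0$, $r \ge 1$ and a dominant $G$-equivariant morphism $\sigma \colon Y \to \Sym^k X$ with the following properties. Let $y \in Y$, let $S$ be the support of $\sigma(y)$, and put $Z := \U(S,r)\, y$.

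$(a)$ The group $\U(S,r)$ acts on $Z$ through a virtually abelian group.

$(b)$ If the canonical bundle $K_X$ is not torsion, then $Z$ is finite.

$(c)$ If $n \ge 3$, then $\dim Z$ is at most the Betti number $b_{n-1}(\tilde X)$.

\noindent
Moreover, $\U$ acts on $Y$ faithfully if $k \ge 1$, and through a commutative group if $k = 0$.
\end{theorem}

When $Z$ is finite, the stabilizer $\U_y$ preserves $S$ and contains a subgroup of finite index of $\U(S,r)$. The orbit of $y$ is then, up to a finite covering, a quotient of a bundle of jets over a configuration space of $X$. The abelian defect in $(a)$ does occur (Remark \ref{defect}).

\begin{corollary}\label{cor1}
Let $X$ satisfy $(*)$, and let $G$ act admissibly on an arbitrary variety $Y$ so that the image of $\U$ is not commutative.

$(a)$ Every $\U$-orbit in $Y$ has dimension at least $n$, and $Y$ is not complete.

$(b)$ If $\dim Y = n$, then there is a $G$-equivariant finite \'etale morphism $Y \to X$.

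$(c)$ If $Y$ is normal, then every $\U$-equivariant morphism $X \to Y$ is injective on rational homology.
\end{corollary}

\begin{corollary}\label{cor2}
Let $X$ satisfy $(*)$, let $G$ be closed, and let $\phi \colon G \to \Aut(X)$ be a homomorphism of ind-groups. Then either $\phi(\U)$ is commutative, or $\phi$ is the conjugation by an automorphism of $X$.
\end{corollary}

\begin{remark}
The surface $\Dp$ is simply connected and its Lie algebra $\fu$ is simple \cite{LR17}. So $\Dp$ is the only surface with a non-trivial admissible action of $\U(\Dp)$, and this action is unique up to conjugation. This contains Theorems 1 and 2 of \cite{LR17}. Since $b_2(\Dp) \ne 0$, the action does not extend admissibly to any affine space containing $\Dp$.

All this rigidity comes from (A2). For $\deg p \ge 3$ the group $\U(\Dp)$ is a free product of two vector groups, and each $\CC^+$-subgroup is conjugate into a factor (see \cite{KL16}, \cite{LR17}). Hence it has many actions satisfying (A1), for example on $\mathbb{P}^1$ through $\mathrm{PSL}_2$.
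\end{remark}

The proofs take place in the Lie algebra, and they also give the following statement. It extends the description of the automorphisms of $\fu$ given in \cite{KR17} for $\A^n$ and in \cite{LR17} for $\Dp$.

\begin{theorem}\label{thm3}
Let $X$ satisfy $(*)$, and let $Y$ be a normal variety with $\dim Y \le n$. Then every homomorphism of Lie algebras $\fu \to \Ve(Y)$ with non-commutative image is the lifting of vector fields along a unique \'etale morphism $Y \to X$.
\end{theorem}

The isotropy algebra of a point of $Y$ has finite codimension in $\fu$, and we have to attach points of $X$ to it. For the full Lie algebra $\Ve(X)$ this is a classical idea (\cite{Gr78}, \cite{Si96}), which relies on the $\OO(X)$-module structure. In general $\fu$ has no such structure. Our substitute is the identity
$$\ad(f\delta) \ad(f'\delta) = \ad(ff'\delta) \ad(\delta) \qquad (f, f' \in \ker \delta).$$
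It produces differential operators with values in $\fu$ under which the preimage of any subalgebra of finite codimension contains an ideal of finite codimension (Section \ref{continuous}). The zeros of these ideals are the points we look for, and a comparison of symbols shows that they move equivariantly (Section \ref{proofexist}). For Theorem \ref{thm2} we show that under $(*)$ there are enough such operators to control all brackets (Sections \ref{potentials} and \ref{proofjets}).

\section{Preliminaries}

For ind-groups we refer to \cite{FK18}, and for locally nilpotent derivations to \cite{Fr17}. We identify vector fields with derivations. If $0 \ne \delta \in \LND(X)$, then $\ker \delta$ is factorially closed and algebraically closed in $\OO(X)$, and it has transcendence degree $n-1$. If $\delta s \ne 0 = \delta^2 s$, then $\ker\delta$ and $s$ generate the field $\CC(X)$. For $f \in \ker \delta$ the field $f\delta$ is again locally nilpotent. Two elements of $\LND(X)$ with the same kernel commute.

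We write $\exp(t\delta)$ for the automorphism with co-morphism $e^{t\delta}$, and $\Ad(g)\xi = (g^*)^{-1} \circ \xi \circ g^*$. The operator $\ad\delta$ is locally nilpotent on $\Ve(X)$, and $\Ad(\exp t\delta) = e^{-t \ad\delta}$. So a subspace of $\Ve(X)$ is $\U$-stable if and only if it is $\fu$-stable, and the same holds for functions and other tensor fields. In particular $\fu$ is a Lie algebra.

\begin{lemma}\label{admissible}
$(a)$ For an admissible action, $\rho$ is a $G$-equivariant homomorphism of Lie algebras.

$(b)$ If $G$ is closed and the action $G \times Y \to Y$ is a morphism of ind-varieties, then it is admissible.
\end{lemma}
\begin{proof}
$(a)$ The equality $\rho(\Ad(g)\xi) = \Ad(g)\rho(\xi)$ holds for $\xi \in \LND(X)$, hence on $\fu$. Put $g = \exp(t\delta)$ and differentiate.

$(b)$ Condition (A1) is clear, and $\rho(c\delta) = c\rho(\delta)$ for $c \in \CC$. Let $\delta_1 + \dots + \delta_m = 0$. The map $\Lie \Aut(X) \to \Ve(X)$ is injective \cite[Section 7]{FK18}, so the curve $g(t) = \exp(t\delta_1) \cdots \exp(t\delta_m)$ in $G$ has zero tangent vector at $t = 0$. Hence the velocity $\sum \rho(\delta_i)(y)$ of $g(t)y$ vanishes for every $y$.
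\end{proof}

The following facts are proved in \cite[Section 1.1 and Theorem 0.1]{AFK13}.

\begin{proposition}\label{orbits}
$(a)$ Consider a group of automorphisms of a variety which is generated by a family of $\CC^+$-actions closed under conjugation. Then every orbit is smooth and locally closed, it is the image of an affine space under a morphism, and its tangent spaces are spanned by the velocity fields of these actions.

$(b)$ If $X$ is smooth, $n \ge 2$ and $\U$ is transitive on $X$, then $\U$ is $k$-transitive for all $k$.
\end{proposition}

A dominant morphism of smooth varieties induces a map of fundamental groups whose image has finite index. So $(a)$ shows that $\pi_1(X)$ is finite under $(*)$. Thus $\tilde X$ is a smooth affine variety. Note also that $(*)$ requires two different kernels, and then $\U$ is not commutative. Indeed, a transitive commutative group acts freely, which contradicts $(b)$.

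\begin{lemma}\label{kernels}
Assume that $\U$ is not commutative.

$(a)$ For $0 \ne \delta_0 \in \LND(X)$ the subalgebras $g^*(\ker\delta_0)$, $g \in \U$, generate the field $\CC(X)$.

$(b)$ Let $\xi_1, \dots, \xi_m$ be non-zero vector fields on $X$, and let $\iota_1, \dots, \iota_k$ be distinct $\CC$-embeddings of $\CC(X)$ into a field. Then there are $0 \ne \delta \in \LND(X)$ and $f \in \ker\delta$ such that all $\xi_i(f)$ are non-zero and the $\iota_j(f)$ are distinct.

$(c)$ Every non-zero ideal of $\fu$ contains a non-zero element of $\LND(X)$.
\end{lemma}
\begin{proof}
$(a)$ There is $0 \ne \delta \in \LND(X)$ with $\ker\delta \ne \ker\delta_0$, and neither kernel contains the other. Take $a \in \ker\delta_0 \setminus \ker\delta$ and $f \in \ker\delta \setminus \ker\delta_0$. The algebra $R$ generated by all $g^*(\ker\delta_0)$ is $\U$-stable, so it contains $f\delta(a)$. This element is not in $\ker\delta_0$, which is factorially closed. Applying $\delta_0$ to it repeatedly we find $s \in R$ with $\delta_0 s \ne 0 = \delta_0^2 s$.

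$(b)$ Let $\ell$ run over the linear maps $\xi_i$ and $\iota_j - \iota_{j'}$, $j \ne j'$. By $(a)$ there are $g_\ell \in \U$ and $f_\ell \in \ker\delta_0$ with $\ell(g_\ell^* f_\ell) \ne 0$. Choose a product $g(t) = \exp(t_1\delta_1) \cdots \exp(t_N\delta_N)$ which takes all the values $g_\ell$, and put $f = g(t)^* \sum c_\ell f_\ell$. Each $\ell(f)$ is a non-zero vector-valued polynomial in $(t,c)$, so a general $(t,c)$ will do.

$(c)$ Fix $0 \ne \delta \in \LND(X)$. Since $\ad\delta$ is locally nilpotent, the ideal contains some $\xi \ne 0$ which commutes with $\delta$. If $\xi(f) \ne 0$ for some $f \in \ker\delta$, then $\xi(f) \in \ker\delta$ and we take $[\xi, f\delta] = \xi(f)\delta$. Otherwise $\xi = c\delta$ with $c \in \CC(X)$ and $\delta c = 0$, so $\xi$ itself is locally nilpotent.
\end{proof}

\begin{remark}\label{examples}
Let $X$ be smooth with $n \ge 2$ and $\U$ transitive. Let $R$ be the algebra generated by the kernels; it is $\U$-stable. If $\SL_2$ acts non-trivially on $X$, then $R$ contains all highest weight vectors, so $R = \OO(X)$. This covers $\A^n$ and the homogeneous spaces of semisimple groups. If $\OO(X)$ is finite over $R$, then the conductor is a non-zero $\U$-stable ideal by Lemma \ref{kernels}$(a)$, and again $R = \OO(X)$. This covers $\Dp$, which is flexible (see \cite{AKZ12}) and finite over the $(x,y)$-plane. Finally, $(*)$ is preserved by products and by multiplication with $\A^1$.
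\end{remark}

We put $\fu(S,r) := \fu \cap \fm_S^r \Ve(X)$.

\begin{lemma}\label{congorbits}
Let $X$ be smooth and let $\U$ act admissibly on $Y$. Then every orbit of $\U(S,r)$ is a smooth locally closed subset of $Y$, possibly disconnected. Its tangent space at a point $y$ is $\{\rho(\xi)(y) \mid \xi \in \fu(S,r)\}$.
\end{lemma}
\begin{proof}
The algebra homomorphisms $\OO(X) \to \OO(X)/\fm_S^r$ form a smooth variety, on which $\U$ acts admissibly. Let $e$ be the quotient map. Its stabilizer is $\U(S,r)$, and the field induced by $\xi \in \fu$ vanishes at $e$ if and only if $\xi \in \fu(S,r)$. The projection of orbits $\U \cdot (e,y) \to \U \cdot e$ is smooth, by generic smoothness and homogeneity. Its fibre over $e$ is $\U(S,r)y$. Now use Proposition \ref{orbits}$(a)$.
\end{proof}

\section{Equivariant embeddings of function fields}\label{embeddings}

From now on $\U$ is not commutative. Let $Y$ be a variety and $\rho \colon \fu \to \Ve(Y)$ a homomorphism of Lie algebras. Let $\Omega$ be an algebraic closure of $\CC(Y)$, and put $W := \Der_\CC(\Omega)$. This is an $\Omega$-vector space of dimension $\dim Y$ which contains $\Ve(Y)$. We extend $\rho$ to an $\Omega$-linear map from $\fu_\Omega := \fu \otimes_\CC \Omega$ to $W$.

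A $\CC$-algebra homomorphism $\iota \colon \OO(X) \to \Omega$ is \emph{equivariant} if $\rho(\xi) \circ \iota = \iota \circ \xi$ for all $\xi \in \fu$. Let $\cE$ be the set of injective equivariant homomorphisms.

\begin{lemma}\label{sigma}
$(a)$ The set $\cE$ has $k \le \dim Y$ elements. If $\dim Y = n$, then $k \le 1$.

$(b)$ The elements of $\cE$ define a rational map $\sigma \colon Y \dashrightarrow \Sym^k X$. It is $G$-equivariant if $\rho$ comes from an admissible action of $G$.

$(c)$ Assume that the kernels of the non-zero elements of $\LND(X)$ generate $\OO(X)$. Then $\iota(\OO(X))$ is integral over $\OO(Y_0)$ for every $\iota \in \cE$ and every non-empty affine open set $Y_0 \subset Y$. If $Y$ is normal, then $\sigma$ is a morphism.
\end{lemma}
\begin{proof}
$(a)$ Given distinct $\iota_1, \dots, \iota_k \in \cE$, take $\delta$ and $f$ as in Lemma \ref{kernels}$(b)$. Choose $w_j \in \Omega[t]$ with value $1$ at $\iota_j(f)$ and value $0$ at the other $\iota_l(f)$, and put $\theta_j = \rho(w_j(f)\delta) \in W$. Then $\theta_j \circ \iota_j = \iota_j \circ \delta \ne 0$ and $\theta_j \circ \iota_l = 0$ for $l \ne j$. So the $\theta_j$ are linearly independent. If $\dim Y = n$, then $\Omega$ is algebraic over $\iota_1(\CC(X))$, so no non-zero derivation vanishes on this subfield. Hence $k \le 1$.

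$(b)$ The Galois group of $\Omega$ over $\CC(Y)$ commutes with $\Ve(Y)$, so it permutes $\cE$. Therefore $\cE$ is a $\CC(Y)$-point of $\Sym^k X$. For $g \in G$ extend the co-morphism of $g$ on $\CC(Y)$ to an automorphism $\tilde g$ of $\Omega$. By Lemma \ref{admissible}$(a)$ the map $\iota \mapsto \tilde g \circ \iota \circ (g^*)^{-1}$ permutes $\cE$. This means that $\sigma \circ g = g \circ \sigma$.

$(c)$ Let $0 \ne \delta \in \LND(X)$, $f \in \ker\delta$ and $\delta a \ne 0$. All the elements
$$\iota(f)^N \iota(\delta a) = \rho(f^N\delta)(\iota a), \qquad N \ge 0,$$
lie in the finitely generated $\OO(Y_0)$-module $\{\theta(\iota a) \mid \theta \in \Ve(Y_0)\}$. So $\iota(f)$ is integral over $\OO(Y_0)$, and the first claim follows. Consequently the pull-backs of regular functions on the affine variety $\Sym^k X$ are integral over $\OO(Y_0)$. They are regular if $Y$ is normal.
\end{proof}

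\section{Proof of the Main Results}

We keep the notation of Section \ref{embeddings}. The main results follow from two propositions, which are proved in Sections \ref{proofexist} and \ref{proofjets}.

\begin{proposition}\label{exist}
If $\rho \colon \fu \to \Ve(Y)$ is injective, then $\cE$ is not empty.
\end{proposition}

\begin{proposition}\label{jets}
Let $X$ satisfy $(*)$, let $Y$ be normal, and let $\sigma \colon Y \to \Sym^k X$ be the morphism of Lemma \ref{sigma}. There is $r \ge 1$ such that the following holds for every $y \in Y$, where $S$ is the support of $\sigma(y)$.

$(a)$ $\rho([\xi,\eta])(y) = 0$ for all $\xi \in \fu(S,r)$ and $\eta \in \fu$.

$(b)$ If $K_X$ is not torsion, then $\rho(\xi)(y) = 0$ for all $\xi \in \fu(S,r)$.

$(c)$ If $n \ge 3$, then the space $\{\rho(\xi)(y) \mid \xi \in \fu(S,r)\}$ has dimension at most $b_{n-1}(\tilde X)$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm1}]
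Since $\U$ acts faithfully, $\ker\rho$ contains no non-zero locally nilpotent field. By Lemma \ref{kernels}$(c)$, $\rho$ is injective. By Proposition \ref{exist} the field $\CC(X)$ embeds in $\Omega$, so $\dim Y \ge n$, and Lemma \ref{sigma} gives $\sigma$. A function which vanishes at the points of all cycles $\sigma(y)$ is killed by the elements of $\cE$, so it is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Take $\sigma$ from Lemma \ref{sigma} and $r$ from Proposition \ref{jets}. For general $y$ the cycle $\sigma(y)$ consists of $k$ distinct points, so $\sigma$ is dominant by Proposition \ref{orbits}$(b)$. If $k \ge 1$, then $\U$ acts faithfully on $\Sym^k X$, hence on $Y$. If $k = 0$, then $S$ is empty and $\rho(\fu)$ is commutative by Proposition \ref{jets}$(a)$, so the image of $\U$ is commutative. Statements $(b)$ and $(c)$ follow from Proposition \ref{jets} and Lemma \ref{congorbits}.

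To prove $(a)$, put $\Gamma = \U(S,r)$. Let $Z_0$ be a component of $Z$ and $\Gamma_0 \subset \Gamma$ its stabilizer. This subgroup has finite index and is transitive on $Z_0$. Let $\fa$ be the restriction of $\rho(\fu(S,r))$ to $Z_0$. It spans all tangent spaces of $Z_0$. As $\sigma$ is constant on $Z$, it is commutative by Proposition \ref{jets}$(a)$. So an element of $\fa$ which has a zero vanishes identically, and $\fa$ trivializes the tangent bundle of $Z_0$.

The frame bundle of $Z_0$ is therefore $Z_0 \times \GL(\fa)$, and $\Gamma_0$ acts on the second factor through its representation on $\fa$. The lifts of the fields of $\fa$ are tangent to the slices $Z_0 \times \{c\}$. Apply Lemma \ref{congorbits} to the bundle of $(\dim Z)$-tuples of tangent vectors of the orbit $\U y$. It shows that the $\Gamma$-orbit of a frame meets only finitely many slices. Hence a subgroup $\Gamma_1 \subset \Gamma_0$ of finite index fixes every element of $\fa$.

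Since $\Gamma_1$ has finitely many orbits in $Z_0$, the local flow of a field in $\fa$ exists for a uniform time, so it is complete. Thus the vector group $\fa$ acts transitively on the manifold $Z_0$ and commutes with $\Gamma_1$. A transitive abelian permutation group is its own centralizer, so $\Gamma_1$ acts on $Z_0$ through an abelian group. The intersection of the conjugates of $\Gamma_1$ in $\Gamma$ has finite index and acts on $Z$ through an abelian group.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
The action lifts to an admissible action on the normalization of $Y$, to which Theorem \ref{thm2} applies with $k \ge 1$. The variety $\Sym^k X$ is affine and its $\U$-orbits have dimension at least $n$. This gives $(a)$. If $\dim Y = n$, then all orbits are open, so $Y$ is a single orbit and $k = 1$. The morphism $\sigma$ is finite and \'etale over a dense open subset of $X$, hence everywhere by homogeneity. This gives $(b)$.

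For $(c)$, note that the stabilizer of $x \in X$ is transitive on $X \setminus \{x\}$. So the composition $X \to Y \to \Sym^k X$ is $x \mapsto k \cdot x$. This map is surjective on rational cohomology. Indeed, for $c \in H^i(X,\QQ)$ with $i > 0$, the symmetric class $\sum_j \mathrm{pr}_j^* c$ on $X^k$ descends to $\Sym^k X$ and pulls back to $kc$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
If $\phi(\U)$ is not commutative, Corollary \ref{cor1}$(b)$ gives a finite \'etale morphism $\sigma \colon X \to X$ with $\sigma \circ \phi(g) = g \circ \sigma$. It has degree one because $\pi_1(X)$ is finite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
By Proposition \ref{jets}$(a)$ we have $k \ge 1$. So $\dim Y = n$ and $k = 1$, and $\sigma \colon Y \to X$ is a morphism with $d\sigma \circ \rho(\xi) = \xi \circ \sigma$. Hence $\rho(\fu)$ spans a space of dimension at least $n$ at each point of $Y$. Vector fields are tangent to the reduced singular locus \cite{Se67}, so $Y$ is smooth and $\sigma$ is \'etale. It is unique because $\cE$ has one element.
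\end{proof}

\begin{remark}\label{defect}
The set $Z$ in Theorem \ref{thm2} can be infinite for every choice of $\sigma$ and $r$. The group $\U(\A^2)$ acts admissibly on $\A^2 \times \A^2 \times \A^1$ by
$$g(a,b,t) = \Big(ga,\ gb,\ t + \int_b^a \big(g^*(x\,dy) - x\,dy\big)\Big).$$
For general $a$ and $b$, every congruence subgroup contains maps $(x,y) \mapsto (x,y+f(x))$ which fix $a$ and $b$ and translate $t$. For a second example let $X = \Dp \times \A^1$, let $\omega_p$ be the volume form of $\Dp$, and let $c$ be a $2$-cycle with $\int_c \omega_p \ne 0$. The flux $g \mapsto \int_c (g^*(t\omega_p) - t\omega_p)$ is a non-zero homomorphism $\U \to \CC^+$. It gives a transitive admissible action on $\A^1$, for which $k = 0$.
\end{remark}

\section{Continuous operators}\label{continuous}

Let $\Omega$ be any field containing $\CC$, and let $\fh \subset \fu_\Omega$ be an $\Omega$-Lie subalgebra of finite codimension. We use the standard filtration (see \cite{GS64})
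$$\fh_0 = \fh, \qquad \fh_{i+1} = \{\xi \in \fh_i \mid [\xi, \fu_\Omega] \subset \fh_i\}.$$
By induction and the Jacobi identity, $[\fh,\fh_i] \subset \fh_i$. So $\fh_{i+1}$ is the kernel of a linear map from $\fh_i$ to $\mathrm{Hom}(\fu_\Omega/\fh, \fu_\Omega/\fh_i)$, and all $\fh_i$ are subalgebras of finite codimension.

\begin{definition}
Let $B$ be a finitely generated commutative $\CC$-algebra. A linear map $Q \colon B \to \fu$ is \emph{continuous} if for all $\Omega$ and $\fh$ as above there is an ideal $I \subset B \otimes_\CC \Omega$ of finite codimension with $Q(I) \subset \fh$.
\end{definition}

The continuous maps form a vector space. If $Q$ is continuous, then so is $Q \circ a$ for every differential operator $a$ on $B$, because $a(I^{j+1}) \subset I$ when $\ord a \le j$. So is $\ad(\eta) \circ Q$ for $\eta \in \fu$, as one sees by replacing $\fh$ with $\fh_1$.

By Lemma \ref{kernels}$(a)$ there are non-zero $\delta_1, \dots, \delta_m \in \LND(X)$, not necessarily distinct, and $f_i \in \ker\delta_i$ such that $f_1, \dots, f_m$ generate the field $\CC(X)$. Put
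$$B = \CC[t_1, \dots, t_m], \qquad \mu \colon B \to \OO(X), \ t_i \mapsto f_i, \qquad J = \ker\mu.$$
Choose $h \in B \setminus J$ such that $B_h \to \OO(X)_{\mu(h)}$ is surjective. Under $(*)$ we take $\mu$ surjective and $h = 1$.

A differential operator $Q \colon B \to \Ve(X)$ can be written uniquely as a finite sum
$$Q(b) = \sum_\alpha \mu(\partial^\alpha b)\, \xi_\alpha, \qquad \xi_\alpha \in \Ve(X).$$
If its order is $d$, then it vanishes on $J^{d+1}$, and its \emph{symbol} is $\sum_{|\alpha| = d} \xi_\alpha \zeta^\alpha \in \Ve(X)[\zeta_1, \dots, \zeta_m]$. Let $\cC$ be the space of continuous differential operators $B \to \fu$. It is a right module over the ring of differential operators on $B$, and it is stable under $Q \mapsto \ad(\eta) \circ Q$ for $\eta \in \fu$.

\begin{lemma}\label{Phi}
There is $\Phi \in \cC$ with $\Phi(1) \ne 0$.
\end{lemma}
\begin{proof}
Let $\delta$ and $\xi$ be vector fields, let $f, f' \in \ker\delta$, and put $\xi' = [\delta,\xi]$. Then $[f'\delta,\xi] = f'\xi' - \xi(f')\delta$ and $\delta(\xi(f')) = \xi'(f')$. Hence
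$$[f\delta,[f'\delta,\xi]] = ff'[\delta,\xi'] - \xi'(ff')\,\delta.$$
The right-hand side depends only on the product $ff'$, so
\begin{equation}\label{key}
\ad(f\delta)\ad(f'\delta) = \ad(ff'\delta)\ad(\delta).
\end{equation}

For $\xi \in \fu$ define a linear map $\Phi \colon B \to \fu$ by
$$\Phi\big(v_1(t_1) \cdots v_m(t_m)\big) = \ad(v_1(f_1)\delta_1)\ad(\delta_1) \cdots \ad(v_m(f_m)\delta_m)\ad(\delta_m)\,\xi.$$
It is a differential operator by the Leibniz rule and the chain rule.

Let $\fh \subset \fu_\Omega$ be a subalgebra of finite codimension. Since $\fh_{2m}$ has finite codimension, there are non-zero $w_i \in \Omega[t]$ with $w_i(f_i)\delta_i \in \fh_{2m}$. The ideal $I = (w_1(t_1), \dots, w_m(t_m))$ has finite codimension. It is spanned by the products $v_1(t_1) \cdots v_m(t_m)$ in which some $v_i$ has the form $w_i v$. By \eqref{key} the $i$-th pair of factors in $\Phi$ then equals $\ad(w_i(f_i)\delta_i)\ad(v(f_i)\delta_i)$, which maps $\fu_\Omega$ into $\fh_{2m-1}$. There are at most $2m-2$ factors to the left of it, and each lowers the index by at most one. So $\Phi(I) \subset \fh$, and $\Phi$ is continuous.

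It remains to choose $\xi$. By Lemma \ref{kernels}$(b)$ there are $0 \ne \delta \in \LND(X)$ and $f \in \ker\delta$ with $\delta_i(f) \ne 0$ for all $i$. For $\xi = f^N\delta$ we get $\Phi(1) = f^{N-2m} v(N)$, where $v(N)$ is a polynomial in $N$ with coefficients in $\Ve(X)$. Its leading coefficient is $\prod_i \delta_i(f)^2 \cdot \delta \ne 0$. So $\Phi(1) \ne 0$ for large $N$.
\end{proof}

\section{Proof of Proposition \ref{exist}}\label{proofexist}

We return to the setting of Section \ref{embeddings}, with $\rho$ not yet assumed injective. The kernel $\fh$ of $\rho \colon \fu_\Omega \to W$ has finite codimension. It is an $\Omega$-Lie subalgebra. Indeed, if $\theta = \sum a_i\rho(\xi_i)$ and $\theta' = \sum b_j\rho(\eta_j)$ vanish, then
$$\sum a_i b_j\, \rho([\xi_i,\eta_j]) = [\theta,\theta'] - \sum \theta(b_j)\rho(\eta_j) + \sum \theta'(a_i)\rho(\xi_i) = 0.$$
So for $Q \in \cC$ the $\Omega$-linear map $\rho \circ Q \colon \Omega[t_1, \dots, t_m] \to W$ vanishes on an ideal of finite codimension. It therefore has a unique finite expansion
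\begin{equation}\label{expansion}
\rho(Q(b)) = \sum_{p \in \Omega^m} \sum_\alpha (\partial^\alpha b)(p)\, w_{p,\alpha}, \qquad w_{p,\alpha} \in W.
\end{equation}
Put $\Lambda_p(Q) = \sum_\alpha w_{p,\alpha}\zeta^\alpha \in W[\zeta]$. Let $d_p(Q)$ be its degree, with $\deg 0 = -\infty$, and let $\lambda_p(Q)$ be its homogeneous part of top degree. The \emph{support} of $Q$ is the finite set of points $p$ with $\Lambda_p(Q) \ne 0$. We need two rules.

(R1) Let $a$ be a differential operator of order $j$ on $B$ with symbol $\bar a(t,\zeta)$. Then $d_p(Q \circ a) \le d_p(Q) + j$, and the part of $\Lambda_p(Q \circ a)$ of degree $d_p(Q) + j$ is $\bar a(p,\zeta)\lambda_p(Q)$.

(R2) Let $\eta \in \fu$. Then $d_p(\ad(\eta) \circ Q) \le d_p(Q) + 1$, and the part of $\Lambda_p(\ad(\eta) \circ Q)$ of degree $d_p(Q) + 1$ is $\big(\sum_i \rho(\eta)(p_i)\,\zeta_i\big)\lambda_p(Q)$.

The first is the Leibniz rule. For the second, take the bracket of \eqref{expansion} with $\rho(\eta)$ for $b \in B$. As $b$ has complex coefficients, we have $\rho(\eta)\big((\partial^\alpha b)(p)\big) = \sum_i (\partial_i\partial^\alpha b)(p)\,\rho(\eta)(p_i)$. The rule now follows from the uniqueness of the expansion.

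If $b \in J$, then $Q \circ b^N = 0$ for large $N$. So by (R1) every point $p$ in the support of $Q$ is a zero of $J$. If moreover $h(p) \ne 0$, we get a homomorphism $\iota_p \colon \OO(X) \to \Omega$ with $\iota_p(f_i) = p_i$.

\begin{lemma}\label{equivariant}
If $p$ lies in the support of some element of $\cC$ and $h(p) \ne 0$, then $\iota_p$ is equivariant.
\end{lemma}
\begin{proof}
We first show that $d_p(Q) - \ord Q$ is bounded from above on $\cC \setminus \{0\}$. The symbols of the elements of $\cC$ span a graded $B[\zeta]$-submodule of $\Ve(X)[\zeta]$. After inverting $h$ it becomes finitely generated, say by the symbols of $Q_1, \dots, Q_l$. So for $Q \in \cC$ there are $N$ and differential operators $a_i$ with $\ord Q_i + \ord a_i \le \ord Q$ such that $Q \circ h^N - \sum Q_i \circ a_i$ has smaller order than $Q$. By (R1) we have $d_p(Q \circ h^N) = d_p(Q)$. Induction on the order gives
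$$d_p(Q) - \ord Q \le \max_i \big(d_p(Q_i) - \ord Q_i\big).$$

Now choose $Q \in \cC$ for which $d_p(Q) - \ord Q$ is maximal. Then $\lambda_p(Q) \ne 0$. Let $\eta \in \fu$, and choose $N$ and $b_i \in B$ with $\mu(h)^N\eta(f_i) = \mu(b_i)$. Consider
$$Q' = \ad(\eta) \circ Q \circ h^N - Q \circ \sum_i b_i\partial_i \ \in \cC.$$
The terms of order $\ord Q + 1$ cancel, so $\ord Q' \le \ord Q$. By maximality, $d_p(Q') \le d_p(Q)$. By (R1) and (R2) this means that
$$\sum_i \big(h(p)^N\rho(\eta)(p_i) - b_i(p)\big)\zeta_i \cdot \lambda_p(Q) = 0.$$
Hence $\rho(\eta)(\iota_p f_i) = b_i(p)/h(p)^N = \iota_p(\eta f_i)$ for all $i$. The derivations $\rho(\eta) \circ \iota_p$ and $\iota_p \circ \eta$ thus agree on $\mu(B)$, and therefore on $\OO(X) \subset \mu(B)_{\mu(h)}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{exist}]
Take $\Phi$ from Lemma \ref{Phi}. For $p$ in its support let $J_p \supset J$ be the ideal of all $b \in B$ with $b(p) = 0$. Suppose that $J_p \ne J$ for all these $p$. Since $J$ is prime, some $b \notin J$ lies in all $J_p$. Then $\rho \circ \Phi \circ b^N = 0$ for large $N$ by \eqref{expansion}. But $\Phi \circ b^N$ has a non-zero symbol and $\rho$ is injective, a contradiction. So $J_p = J$ for some $p$. Then $h(p) \ne 0$ and $\iota_p$ is injective, and $\iota_p \in \cE$ by Lemma \ref{equivariant}.
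\end{proof}

\section{Divergence and potentials}\label{potentials}

In the last two sections $X$ satisfies $(*)$, and we write $T = \Ve(X)$. Tensor products of modules are taken over $\OO(X)$.

Suppose first that $K_X^{\otimes e}$ is trivial for some $e \ge 1$. Units are constant on the orbits of $\CC^+$-actions, so $\OO(X)^* = \CC^*$. A generator of $K_X^{\otimes e}$ is therefore unique up to a scalar, and it is $\U$-invariant. On $\tilde X$ it is the $e$-th power of a volume form $\omega$. Contraction with $\omega$ turns the de Rham differential into operators on polyvector fields. They do not change when $\omega$ is multiplied by a constant, so they descend to $\U$-equivariant operators
$$\Delta \colon \textstyle\bigwedge^i T \to \bigwedge^{i-1} T, \qquad \Delta \circ \Delta = 0.$$
We fix the signs so that $\Delta = \di$ on $T$, and $\Delta(u\,\partial_i \wedge \partial_j) = (\partial_i u)\partial_j - (\partial_j u)\partial_i$ in local coordinates with $\omega = dx_1 \wedge \dots \wedge dx_n$. Then $\di$ vanishes on $\fu$, and
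\begin{equation}\label{bracket}
\Delta(\xi \wedge \eta) = [\xi,\eta] \qquad \text{for } \xi, \eta \in \fu.
\end{equation}
If $n = 2$, let $\pi$ be the bivector dual to $\omega$. The formula $D(\xi \otimes \pi) = \di(\xi)\,\pi$ descends in the same way to an operator $D \colon T \otimes \bigwedge^2 T \to \bigwedge^2 T$.

We define a module $E$ of \emph{potentials} and an operator $P \colon E \to T$ by
$$(E,P) = \begin{cases}
(T,\ \mathrm{id}) & \text{if $K_X$ is not torsion},\\
(\bigwedge^2 T,\ \Delta) & \text{if $K_X$ is torsion and $n \ge 3$},\\
(T \otimes \bigwedge^2 T,\ \Delta \circ D) & \text{if $K_X$ is torsion and $n = 2$}.
\end{cases}$$
Let $\cN$ be the space of continuous differential operators $\OO(X) \to \fu$. The aim of this section is the following statement.

\begin{proposition}\label{potential}
For every $\gamma \in E$ the operator $u \mapsto P(u\gamma)$ belongs to $\cN$.
\end{proposition}

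The inclusion $P(E) \subset \fu$ is known for $\A^n$ \cite{An90} and for $\Dp$ \cite{KL16}; what we need is the continuity. The idea of spreading a non-zero module over $X$ by transitivity is taken from \cite{KK08}.

\begin{lemma}\label{isotropy}
Let $x \in X$. The linear parts at $x$ of the fields in $\fu$ which vanish at $x$ form a Lie algebra containing $\mathfrak{sl}(T_xX)$. If $K_X$ is not torsion, it equals $\mathfrak{gl}(T_xX)$.
\end{lemma}
\begin{proof}
By transitivity we may take $x$ general. Then there are $\delta_1, \dots, \delta_n \in \LND(X)$ whose values at $x$ form a basis, and such that the differentials of $\ker\delta_i$ at $x$ span the annihilator of $\delta_i(x)$. The fields $f\delta_i$ with $f \in \ker\delta_i$ and $f(x) = 0$ give all off-diagonal elementary matrices in this basis. These generate $\mathfrak{sl}(T_xX)$.

Suppose that all linear parts have trace zero. By Proposition \ref{orbits}$(a)$ the $\U$-orbit of a non-zero vector in the total space of $K_X$ has dimension $n$. So the stabilizer of $x$ acts on the fibre of $K_X$ through a finite group, of order $e$ say. The image of this orbit in $K_X^{\otimes e}$ is an orbit which maps bijectively, hence isomorphically, onto $X$. Thus $K_X^{\otimes e}$ is trivial.
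\end{proof}

The space $\cN$ is not zero. Indeed, the operator $\Phi$ of Lemma \ref{Phi} factors through $B/J^c$ for some $c$. Since $X$ is smooth, the surjection $B/J^c \to \OO(X)$ has a section $s$ which is an algebra homomorphism. Then $\Phi \circ s$ is a continuous differential operator, and it does not vanish at $1$.

Let $j$ be the least order of a non-zero element of $\cN$, and let $\cN_j$ consist of the elements of order at most $j$. It is a right $\OO(X)$-module, stable under the action $Q \mapsto \Ad(g) \circ Q \circ g^*$ of $\U$. The symbol map identifies it with a $\U$-stable submodule of $\Sym^j T \otimes T$. By transitivity this submodule is a subbundle. Fix $x \in X$ and put $V = T_xX$. By Lemma \ref{isotropy} the fibre at $x$ is a non-zero $\SL(V)$-submodule $M \subset \Sym^j V \otimes V$.

We view an element $q$ of $\Sym^j V \otimes V$ as a homogeneous polynomial map $\zeta \mapsto q(\zeta)$ from $V^*$ to $V$. For $j \ge 1$ this module is the sum of two non-isomorphic simple submodules. One is a copy of $\Sym^{j+1} V$ and contains $\zeta_1^j e_1$, where $e_1, \dots, e_n$ is a basis of $V$ and $\zeta_i = \zeta(e_i)$. The other is
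$$Z_j = \{q \mid \zeta(q(\zeta)) = 0 \text{ for all } \zeta \in V^*\}.$$

\begin{lemma}\label{order}
Either $j = 0$ and $M = V$, or $j = 1$ and $M = Z_1$, or $j = n = 2$ and $M = Z_2$.
\end{lemma}
\begin{proof}
The case $j = 0$ is clear, so let $j \ge 1$. Take $Q \in \cN_j$, $\delta \in \LND(X)$ and $f \in \ker\delta$. The operator
$$Q' = \ad(f^2\delta) \circ Q - 2\ad(f\delta) \circ Q \circ f + \ad(\delta) \circ Q \circ f^2$$
belongs to $\cN$. Put $Q_1 = fQ - Q \circ f$ and $Q_2 = fQ_1 - Q_1 \circ f$. From $[f\delta,\xi] = [\delta,f\xi] - \xi(f)\delta$ we get
$$Q'(u) = [\delta, Q_2(u)] - 2\,Q_1(u)(f)\,\delta.$$
So $\ord Q' < j$, and hence $Q' = 0$. Let $q \in M$ be the symbol of $Q$ at $x$, and put $v = \delta(x)$ and $\varphi = d_xf$. The symbols of $Q_1$ and $Q_2$ in degrees $j-1$ and $j-2$ are $-\partial_\varphi q$ and $\partial_\varphi^2 q$. Therefore
\begin{equation}\label{test}
\zeta(v)\,\partial_\varphi^2 q + 2\,\varphi(\partial_\varphi q)\,v = 0 \qquad \text{for all } q \in M.
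\end{equation}
We can choose $\delta$ and $f$ with $v \ne 0$ and $\varphi \ne 0$. Since $M$ is $\SL(V)$-stable, \eqref{test} then holds for all pairs $(v,\varphi)$ with $\varphi(v) = 0$.

Take $\varphi = e_1^*$. For $q = \zeta_1^j e_1$ and $v = e_2$ the $e_2$-component of the left-hand side is $2j\zeta_1^{j-1} \ne 0$. So $M = Z_j$, and $M$ contains $q = \zeta_1^{j-1}(\zeta_2 e_1 - \zeta_1 e_2)$. For this $q$ and $v = e_2$ the $e_1$-component is $(j-1)(j-2)\zeta_1^{j-3}\zeta_2^2$, so $j \le 2$. If $j = 2$ and $n \ge 3$, then $v = e_3$ gives $2(\zeta_2 e_3 - \zeta_3 e_2) \ne 0$, which is impossible.
\end{proof}

\begin{lemma}\label{nontorsion}
If $K_X$ is not torsion, then $j = 0$.
\end{lemma}
\begin{proof}
Suppose that $j \ge 1$, so that $M = Z_j$. By Lemma \ref{isotropy} some $\varepsilon \in \fu$ vanishes at $x$ and has the identity as its linear part. In suitable formal coordinates at $x$ we have $\varepsilon = \sum x_i\partial_i$. Let $\di_0$ be the divergence with respect to $dx_1 \wedge \dots \wedge dx_n$.

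The map $Q \mapsto \ad(\varepsilon) \circ Q - Q \circ \varepsilon$ preserves $\cN_j$, and hence its completion $\hat\cN_j$ at $x$. This completion is a closed subspace of the space of formal operators of order at most $j$. The operator $u \mapsto x^\alpha(\partial^\beta u)\,\partial_i$ is an eigenvector with eigenvalue $|\alpha| - |\beta| - 1$, and a closed stable subspace contains the eigencomponents of its elements. If $Q \in \cN_j$ has symbol $q$ at $x$, its component of eigenvalue $-j-1$ is the operator $q(\partial)$ with constant coefficients. So $\hat\cN_j$ contains the operators $q(\partial)$, $q \in M$. By Nakayama's lemma they generate it as a right module. Since $M = Z_j$, they satisfy $\di_0 \circ\, q(\partial) = 0$.

It follows that $\di_0$ vanishes on the span $\fa$ of the values of the operators in $\cN_j$. This space is non-zero and $\U$-stable. So $[\fu,\fa] \subset \fa$, and $\fa$ spans $V$ by Lemma \ref{isotropy}. For $\xi \in \fa$ and $\eta \in \fu$ we get $0 = \di_0[\xi,\eta] = \xi(\di_0\eta)$, so $\di_0\eta$ is constant. For $0 \ne \delta \in \LND(X)$ and non-constant $f \in \ker\delta$, both $\di_0\delta$ and $\di_0(f\delta) = f\di_0\delta$ are constant, so $\di_0\delta = 0$. Thus $\di_0$ vanishes on $\fu$. This contradicts $\di_0\varepsilon = n$.
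\end{proof}

\begin{proof}[Proof of Proposition \ref{potential}]
If $K_X$ is not torsion, then by Lemmas \ref{order} and \ref{nontorsion} the space $\cN$ contains all operators of order zero, as claimed.

Let $K_X$ be torsion. Then $\di \circ\, Q = 0$ for all $Q \in \cN$. An operator of order zero with this property vanishes, since $\di(u\xi) = u\di\xi + \xi(u)$. An operator of order at most one with this property has a skew-symmetric symbol. So it equals $u \mapsto \Delta(u\beta)$ for a unique $\beta \in \bigwedge^2 T$. In particular $j \ge 1$.

If $j = 1$, then $M = Z_1$, and $\cN$ contains all the operators $u \mapsto \Delta(u\beta)$. For $n \ge 3$ this is the claim. For $n = 2$ it implies the claim, because $D(u\gamma) = \sum a_l(u)\beta_l$ with $\beta_l \in \bigwedge^2 T$ and differential operators $a_l$ on $\OO(X)$.

There remains the case $j = n = 2$. For $\gamma \in E$ the symbol of $u \mapsto P(u\gamma)$ lies in $Z_2$ at every point. So it is the symbol of a unique $Q_\gamma \in \cN_2$. The difference has order at most one, and thus
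$$Q_\gamma(u) - P(u\gamma) = \Delta(u\,\beta(\gamma))$$
for a unique $\beta(\gamma) \in \bigwedge^2 T$. The map $\beta$ is $\OO(X)$-linear and $\U$-equivariant. On each fibre it gives an $\SL_2$-equivariant map $V \otimes \bigwedge^2 V \to \bigwedge^2 V$, which must be zero. Hence $P(u\gamma) = Q_\gamma(u)$.
\end{proof}

\section{Proof of Proposition \ref{jets}}\label{proofjets}

Write $\cE = \{\iota_1, \dots, \iota_k\}$. We first show that the value of $\rho(P\gamma)$ at $y$ depends only on a finite jet of $\gamma$ along $\sigma(y)$.

\begin{lemma}\label{finitejet}
There is $r \ge 1$ such that $\rho(P\gamma)(y) = 0$ for all $y \in Y$ and all $\gamma \in \fm_S^{r-1}E$, where $S$ is the support of $\sigma(y)$.
\end{lemma}
\begin{proof}
Let $\gamma$ run over a finite set of generators of $E$. By Proposition \ref{potential} the operators $b \mapsto P(\mu(b)\gamma)$ belong to $\cC$. As $h = 1$, each point $p$ of their supports gives an equivariant homomorphism $\iota_p$ by Lemma \ref{equivariant}. Its kernel is a proper $\U$-stable ideal, hence zero. So $\iota_p \in \cE$. By \eqref{expansion} there is $s$ such that
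\begin{equation}\label{vanish}
\rho\Big(P\Big(\prod_{i=1}^k \prod_{l=1}^s \big(u_{il} - \iota_i(u_{il})\big) \cdot \gamma\Big)\Big) = 0 \qquad \text{for all } u_{il} \in \OO(X),\ \gamma \in E.
\end{equation}
Here $P$ and $\rho$ are extended $\Omega$-linearly, and the product is $1$ if $k = 0$.

Let $Y_0$ be an affine neighbourhood of $y$, and let $A \subset \Omega$ be the algebra generated by $\OO(Y_0)$ and the images of the $\iota_i$. It is finite over $\OO(Y_0)$ by Lemma \ref{sigma}$(c)$. So the evaluation at $y$ extends to a homomorphism $\chi \colon A \to \CC$. The $\chi \circ \iota_i$ are the evaluations at points $x_i \in X$, and $\sigma(y) = x_1 + \dots + x_k$.

When expanded, \eqref{vanish} is a relation $\sum c_\nu\rho(\xi_\nu) = 0$ with $c_\nu \in A$ and $\xi_\nu \in \fu$. Apply it to an arbitrary element of $\OO(Y_0)$, and then apply $\chi$. We get $\sum \chi(c_\nu)\rho(\xi_\nu)(y) = 0$. This says that $\rho(P\gamma)(y) = 0$ for all $\gamma \in \fm_{x_1}^s \cdots \fm_{x_k}^s E$. So we can take $r = ks + 1$.
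\end{proof}

\begin{proof}[Proof of Proposition \ref{jets}]
Take $r$ from Lemma \ref{finitejet}, and let $\xi \in \fu(S,r)$ and $\eta \in \fu$. If $K_X$ is not torsion, then $P$ is the identity, and both $\xi$ and $[\xi,\eta]$ lie in $\fm_S^{r-1}E$. All three statements follow in this case. So let $K_X$ be torsion.

Suppose that $\theta \in \fu$ and that the closed form $i_\theta\omega$ has class zero in $H^{n-1}(\tilde X,\CC)$. The cohomology of a smooth affine variety is computed by its algebraic de Rham complex, so $\theta = \Delta\beta$ for a bivector field $\beta$ on $\tilde X$. After averaging over the covering group we may assume that $\beta \in \bigwedge^2 T$.

$(a)$ If $n \ge 3$, then $[\xi,\eta] = P(\xi \wedge \eta)$ by \eqref{bracket}, and Lemma \ref{finitejet} applies. Let $n = 2$. Since $H^1(\tilde X,\CC) = 0$, we have $\eta = \Delta\beta$ with $\beta \in \bigwedge^2 T$. Writing $\beta = u\pi$ on $\tilde X$, we find
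$$\xi \wedge \eta = \xi(u)\,\pi = \di(u\xi)\,\pi = D(\xi \otimes \beta).$$
So $[\xi,\eta] = P(\xi \otimes \beta)$, and Lemma \ref{finitejet} applies again.

$(c)$ It suffices to show that $\rho(\xi)(y) = 0$ whenever the class of $i_\xi\omega$ vanishes. In this case $\xi = \Delta\beta$ with $\beta \in E$. Let $x \in S$. By the formal Poincar\'e lemma, $\xi = \Delta\beta_x$ for a formal bivector field $\beta_x$ which vanishes to order at least $r$ at $x$. Since $n \ge 3$, the same lemma gives a formal trivector field $\tau_x$ with $\beta - \beta_x = \Delta\tau_x$. Choose $\tau \in \bigwedge^3 T$ which agrees with $\tau_x$ modulo $\fm_x^{r+1}$ for all $x \in S$. Then $\beta - \Delta\tau \in \fm_S^r E$ and $\xi = P(\beta - \Delta\tau)$. By Lemma \ref{finitejet} we get $\rho(\xi)(y) = 0$.
\end{proof}

\begin{thebibliography}{AFK13}

\bibitem[An90]{An90} E.~Anders\'en, \emph{Volume-preserving automorphisms of $\CC^n$}, Complex Variables Theory Appl. \textbf{14} (1990), 223--235.

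\bibitem[AFK13]{AFK13} I.~Arzhantsev, H.~Flenner, S.~Kaliman, F.~Kutzschebauch, M.~Zaidenberg, \emph{Flexible varieties and automorphism groups}, Duke Math. J. \textbf{162} (2013), 767--823.

\bibitem[AKZ12]{AKZ12} I.~Arzhantsev, K.~Kuyumzhiyan, M.~Zaidenberg, \emph{Flag varieties, toric varieties, and suspensions: three instances of infinite transitivity}, Sb. Math. \textbf{203} (2012), 923--949.

\bibitem[CRX23]{CRX23} S.~Cantat, A.~Regeta, J.~Xie, \emph{Families of commuting automorphisms, and a characterization of the affine space}, Amer. J. Math. \textbf{145} (2023), 413--434.

\bibitem[CM23]{CM23} L.~Chen, K.~Mann, \emph{Structure theorems for actions of homeomorphism groups}, Duke Math. J. \textbf{172} (2023), 915--962.

\bibitem[Fr17]{Fr17} G.~Freudenburg, \emph{Algebraic theory of locally nilpotent derivations}, 2nd ed., Springer, 2017.

\bibitem[FK18]{FK18} J.-P.~Furter, H.~Kraft, \emph{On the geometry of the automorphism groups of affine varieties}, arXiv:1809.04175.

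\bibitem[Gh91]{Gh91} \'E.~Ghys, \emph{Prolongements des diff\'eomorphismes de la sph\`ere}, Enseign. Math. (2) \textbf{37} (1991), 45--59.

\bibitem[Gr78]{Gr78} J.~Grabowski, \emph{Isomorphisms and ideals of the Lie algebras of vector fields}, Invent. Math. \textbf{50} (1978), 13--33.

\bibitem[GS64]{GS64} V.~Guillemin, S.~Sternberg, \emph{An algebraic model of transitive differential geometry}, Bull. Amer. Math. Soc. \textbf{70} (1964), 16--47.

\bibitem[Hu15]{Hu15} S.~Hurtado, \emph{Continuity of discrete homomorphisms of diffeomorphism groups}, Geom. Topol. \textbf{19} (2015), 2117--2154.

\bibitem[KK08]{KK08} S.~Kaliman, F.~Kutzschebauch, \emph{Criteria for the density property of complex manifolds}, Invent. Math. \textbf{172} (2008), 71--87.

\bibitem[Kr17]{Kr17} H.~Kraft, \emph{Automorphism groups of affine varieties and a characterization of affine $n$-space}, Trans. Moscow Math. Soc. \textbf{78} (2017), 171--186.

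\bibitem[KR17]{KR17} H.~Kraft, A.~Regeta, \emph{Automorphisms of the Lie algebra of vector fields on affine $n$-space}, J. Eur. Math. Soc. \textbf{19} (2017), 1577--1588.

\bibitem[KL16]{KL16} F.~Kutzschebauch, M.~Leuenberger, \emph{The Lie algebra generated by locally nilpotent derivations on a Danielewski surface}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) \textbf{15} (2016), 183--207.

\bibitem[LR17]{LR17} M.~Leuenberger, A.~Regeta, \emph{Automorphism groups of Danielewski surfaces}, arXiv preprint, October 2017.

\bibitem[LRU22]{LRU22} A.~Liendo, A.~Regeta, C.~Urech, \emph{On the characterization of Danielewski surfaces by their automorphism groups}, Transform. Groups \textbf{27} (2022), 181--187.

\bibitem[PT77]{PT77} R.~Palais, C.-L.~Terng, \emph{Natural bundles have finite order}, Topology \textbf{16} (1977), 271--277.

\bibitem[RvS21]{RvS21} A.~Regeta, I.~van Santen, \emph{Characterizing smooth affine spherical varieties via the automorphism group}, J. \'Ec. polytech. Math. \textbf{8} (2021), 379--414.

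\bibitem[Se67]{Se67} A.~Seidenberg, \emph{Differential ideals in rings of finitely generated type}, Amer. J. Math. \textbf{89} (1967), 22--42.

\bibitem[Si96]{Si96} T.~Siebert, \emph{Lie algebras of derivations and affine algebraic geometry over fields of characteristic $0$}, Math. Ann. \textbf{305} (1996), 271--286.

\end{thebibliography}

\end{document}
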